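# Motion by Curvature of Planar Networks with Generic Surface Tensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the motion by curvature of planar networks with any number of triple junctions, in which each curve carries a surface tension depending on the two phases it separates. We assume that the ratios of the tensions are less than $\sqrt2$. For an explicit open set of tensions of full measure, we prove that every interior blow up has multiplicity one, that there are no Type II singularities, and that the curvature is unbounded only where a grain vanishes.

We also prove a lower bound on the rate of coarsening which holds through all topological changes. Unless the tensions admit a stationary tessellation of the plane, the grain size of every flat flow is at least of order $\sqrt t$, in a logarithmic average.

**Contents.** 1. Introduction and Basic Definitions. 2. Definitions and Preliminaries. 3. A Priori Estimates. 4. Geometric Properties of the Networks. 5. Blow Up and Self-Similar Solutions. 6. Multiplicity One. 7. Type II Singularities. 8. Coarsening. 9. Open Problems.

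## 1. Introduction and Basic Definitions

A planar network moving by curvature is both the classical model of grain growth [Mu] and the most elementary mean curvature flow with singular points. This leads to two questions: what the network looks like at a singular time, and whether its grains must grow. We study both when the surface tensions are generic.

Mantegazza, Novaga and Tortorelli [MNT] began the analysis of singularities with one triple junction and equal tensions. They excluded Type I singularities as long as no curve shrinks, and conjectured that no singularity at all occurs in that case. This was proved in [MMN] (see also [INS]), and two junctions were treated in [MNP1].

For general networks, the theory of [MNPS, MNP2] is conditional on the *multiplicity-one conjecture*, according to which two different parts of the network never converge to the same curve in a blow up. The quantity that excludes this in [MNT] ceases to be monotone when there are more than two junctions. The rate at which the curvature blows up at a collapsing grain is also left open in these works.

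As for growth, the grain size is expected to increase like $\sqrt t$ [BT]. The coarsening estimates initiated by Kohn and Otto [KO] bound such rates from above. With equal tensions no universal bound from below can hold, since the honeycomb does not move. Unequal tensions were studied by Cahn [Ca], and the simulations of Holm, Srolovitz and Cahn [HSC] show normal grain growth whenever only triple junctions are present.

Throughout the paper we fix $q\ge3$ phases and tensions
$$\sigma_{ij}=\sigma_{ji}\in[1,\sqrt2)\quad(i\ne j),\qquad \sigma_{ii}=0 .$$
In this range only triple junctions minimize the energy (Lemma 8.1). The ambient space $\Omega$ is an open subset of $\mathbb R^2$ or a flat square torus.

**Definition 1.1.** A *regular network* $\mathbb S$ is a finite union of compact embedded $C^2$ curves (*edges*, possibly closed) that meet only at their ends, together with a phase for each component of $\Omega\setminus\mathbb S$ (*grain*). The two sides of an edge have different phases $i,j$, and the edge has *weight* $\sigma=\sigma_{ij}$. Every end of an edge is either on $\partial\Omega$ or at a triple junction, where the outgoing unit tangents satisfy the *Herring condition* $\sum\sigma\tau=0$.

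A *smooth flow* is a smooth isotopy $\mathbb S_t$, $t\in[0,T)$, of regular networks with normal velocity equal to the curvature and with fixed ends on $\partial\Omega$.

This is the system of Bronsard and Reitich [BR]. For distinct $i,j,l$, let $\alpha_i(j,l)$ be the angle opposite to $\sigma_{jl}$ in the triangle with sides $\sigma_{ij},\sigma_{il},\sigma_{jl}$. By the Herring condition, it is the exterior angle of a grain of phase $i$ at a junction with phases $j$ and $l$.

**Definition 1.2.** A *chain* of phase $i$ is a sequence $j_0,\dots,j_m$, $m\geq1$, of phases different from $i$, with consecutive terms distinct. It is *closed* if $j_m=j_0$. Its *turning* is $\Theta=\sum_{a=1}^m\alpha_i(j_{a-1},j_a)$. The tensions are *non-resonant* if no closed chain has turning $2\pi$.

Non-resonant tensions form an open set of full measure (Lemma 2.1). For three phases, the condition is that no angle of the triangle of tensions equals $\pi/3$ or $\pi/4$. Equal tensions are resonant, but are limits of non-resonant ones.

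Let $\mu_t=\sigma\mathcal H^1\llcorner\mathbb S_t$. Given $x_0\in\Omega$ and $T<\infty$, let $\tilde\mu_t$ be the corresponding measure of $(\mathbb S_t-x_0)/\sqrt{2(T-t)}$. A *blow up limit* is a weak limit of $\tilde\mu_{t_j}$ along a sequence $t_j\to T$.

**Theorem A.** *Let the tensions be non-resonant. Every blow up limit of a smooth flow, at any $x_0\in\Omega$, is an embedded self-similarly shrinking network (possibly empty) with finitely many edges, each of multiplicity one.*

Vertices of order greater than three may occur in the limit, as when an edge collapses.

**Theorem B.** *Let the tensions be non-resonant and let $\mathbb S_t$, $t\in[0,T)$, be a smooth flow. Every $x_0\in\Omega$ has a neighborhood in which $k^2\le C/(T-t)$. The curvature is bounded near $x_0$ if and only if no grain shrinks to $x_0$ as $t\to T$.*

In particular, if the lengths of the edges stay away from zero, the curvature is locally bounded in $\Omega$. This is the regularity conjectured in [MNT], now for networks of any topology.

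For the second question, $\Omega$ is a torus. We consider two classes of evolutions with topological changes:

- *piecewise smooth flows*, that is, concatenations of smooth flows whose energy does not increase at the locally finitely many transition times;
- *flat flows*, that is, limits of minimizing movements, which exist for all times (Section 8).

Let $e(t)$ be the energy and $n(t)$ the number of junctions, both per unit area. Then $1/e$ measures the mean distance between interfaces and $e/n$ the mean length of an edge. We define the *grain size* as
$$D(t)=\max\{1/e(t),\ e(t)/n(t)\},$$
with $D=+\infty$ if $n=0$. A *static tessellation* is a locally finite regular network in $\mathbb R^2$ whose grains are bounded convex polygons. It is a solution that never coarsens, and it does not exist for non-resonant tensions.

**Theorem C.** *Suppose that the tensions admit no static tessellation. There are $c,C>0$, depending only on the tensions, such that every piecewise smooth flow and every flat flow, on any square torus, satisfies*
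$$e(t_2)^2+c\int_{t_1}^{t_2}n(t)^2\,dt\le e(t_1)^2\qquad(0\le t_1\le t_2),\tag{1.1}$$
$$\int_0^T\frac{dt}{D(t)^2}\le C\log\bigl(2+e(0)^2T\bigr)\qquad(T>0).\tag{1.2}$$

By (1.2), the times $t\le T$ at which $D(t)\le\varepsilon\sqrt t$ have $dt/t$-measure at most $C\varepsilon^2\log(2+e(0)^2T)$. The exponent $1/2$ is the one dictated by parabolic scaling. By (1.1), junctions are present only for a set of times of finite measure. If the grains are not elongated, in the sense that $n\ge\kappa e^2$, then (1.1) gives the pointwise bound $e(t)\le C/(\kappa\sqrt t)$.

The three theorems rest on one observation. By the Gauss–Bonnet formula, a grain with straight sides needs turning $2\pi$, and a thin layer can end without large curvature only through a turning $\pi$. Non-resonance forbids both. The first prohibition forces dissipation. The second confines higher multiplicity to curves without vertices, and we exclude these by a parabolic argument.

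**Remark 1.3.** The proofs of Theorems A and B use only the chains that occur in the given network. They therefore also cover equal tensions with at most two junctions. They do not settle the multiplicity-one conjecture for equal tensions in general.

## 2. Definitions and Preliminaries

We write $s$ for arclength, $\tau,\nu$ for the unit tangent and normal, and $\underline k=k\nu$ for the curvature vector. The *energy* $\mathcal E$ is the total weighted length, and $N$ is the number of junctions. A *loop* is a simple closed curve contained in the network.

**Lemma 2.1.** *The resonant tensions form a finite union of proper analytic subsets. For non-resonant tensions there is $\delta\in(0,1)$ such that every chain satisfies $\Theta\ge\delta$ and $|\Theta-\pi|\ge\delta$, and every closed chain satisfies $|\Theta-2\pi|\ge\delta$.*

*Proof.* All the angles $\alpha_i(j,l)$ lie in $(2\pi/9,\pi/2)$, so only finitely many chains can have turning at most $3\pi$. The turning is analytic in the tensions and strictly increasing in $\sigma_{j_0j_1}$. A chain with turning $\pi$, followed by its reverse, is a closed chain with turning $2\pi$. ∎

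Let $G$ be a grain that does not touch $\partial\Omega$ and is relatively compact, and let $\Theta(G)$ be the sum of its exterior angles. The Gauss–Bonnet formula gives the von Neumann–Mullins law with unequal angles (compare [Mu, Ca]):
$$\int_{\partial G}k\,ds=2\pi\chi(G)-\Theta(G),\qquad \frac{d|G|}{dt}=\Theta(G)-2\pi\chi(G).\tag{2.1}$$
Every loop in a ball of $\Omega$ encloses a grain that is a disc, bounded by an innermost loop. Hence, for non-resonant tensions,
$$\int_{\mathbb S\cap B}|k|\,ds\ge\delta\quad\text{for every ball $B\subset\Omega$ containing a loop.}\tag{2.2}$$

The Herring condition cancels the junction terms in the identities
$$\int\operatorname{div}^{\top}X\,d\mu_t=-\int\langle X,\underline k\rangle\,d\mu_t,\qquad 
\frac d{dt}\int\varphi\,d\mu_t=\int\bigl(\varphi_t+\langle\nabla\varphi,\underline k\rangle-\varphi k^2\bigr)d\mu_t,\tag{2.3}$$
where $X$ and $\varphi$ have compact support in $\Omega$. Huisken's monotonicity formula [Hu] and its local version [Ec, Chapter 4] follow from (2.3). We use three standard consequences.

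**(M1)** There is $\Lambda$ such that $\mu_t(B_r(x))\le\Lambda r$ for all small balls near $x_0$ and all $t$ near $T$.

**(M2)** With $\xi=-\frac12\log(T-t)$, for every $R$ we have
$$\int^{\infty}\!\!\int_{B_R}|\underline k+x^\perp|^2\,d\tilde\mu\,d\xi<\infty.$$

**(M3)** The Gaussian density is at least $1$ at every point of the network and at least $3/2$ at every junction. It is upper semicontinuous under convergence of points and flows.

We also use White's local regularity theorem [W2] in the following form.

**(W)** Suppose that smooth flows of properly embedded curves in $B\times(t_1,t_2)$ have bounded length and converge as measures, for almost every $t$, to a flow of multiplicity one (possibly empty) that is smooth up to time $t_2$. Then their curvatures and all their derivatives are uniformly bounded in $B'\times(t',t_2)$, for $B'\Subset B$, $t'>t_1$ and large index.

## 3. A Priori Estimates

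The next proposition adapts the integral estimates of [MNT, Section 3] and their version for trees in [MNPS, MNP2]. Its constants do not depend on the lengths of the edges.

**Proposition 3.1.** *For every $K$ there are $T_0,C>0$ with the following property. Let $\mathbb S_t$, $0\le t<T_1\le T_0$, be a smooth flow in $B_3$. Suppose that at every time:*

- *there are at most $K$ junctions, all in $B_1$, and there are no loops;*
- *the length is at most $K$;*
- *$|k|+|k_s|+|k_{ss}|\le K$ in $B_3\setminus B_1$.*

*If $\int_{\mathbb S_0}k^2\,ds\le K$, then $k^4\le C/t$.*

*Proof.* Orient the edges at a junction away from it, and write its velocity as $k_i\nu_i+\lambda_i\tau_i$, $i=1,2,3$. A dot denotes the time derivative along the junction. We have $|\lambda_i|\le C\max_l|k_l|$, and the Herring condition gives $\sum\sigma k=\sum\sigma\dot k=0$. The three tangents rotate with the same angular velocity $\omega=k_s+\lambda k$.

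Let $Q=\sum\sigma\lambda k^2$, summed over all junctions. At one junction, the complex numbers $\lambda_i+\mathrm{i}k_i$ differ by constant factors of modulus one, so $\dot\lambda_ik_i-\lambda_i\dot k_i$ does not depend on $i$. Multiplying by $\sigma_ik_i$ and summing gives $\sum\sigma\dot\lambda k^2=\sum\sigma\lambda k\dot k$. Hence $\dot Q=3\sum\sigma\lambda k\dot k$.

Fix a cutoff $\varphi$ supported in $B_3$ and equal to $1$ on $B_2$. In the normal parametrization,
$$k_t=k_{ss}+k^3,\qquad (k_s)_t=k_{sss}+4k^2k_s,\qquad (ds)_t=-k^2ds.$$
At the junctions,
$$\sum\sigma kk_s=-Q,\qquad k_{ss}=\dot k-k^3-\lambda k_s,\qquad \sum\sigma k_s\dot k=-\dot Q/3.$$
Integration by parts therefore gives
$$\frac d{dt}\int\varphi k^2d\mu_t\le-2\int\varphi k_s^2d\mu_t+\int\varphi k^4d\mu_t+Q+C,\tag{3.1}$$
$$\frac d{dt}\Bigl(\int\varphi k_s^2d\mu_t-\tfrac23Q\Bigr)\le-2\int\varphi k_{ss}^2d\mu_t+7\int\varphi k^2k_s^2d\mu_t+\sum\sigma(2k^3k_s+\lambda k_s^2)+C.\tag{3.2}$$

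Set $A_m=1+\int(\partial_s^mk)^2ds$. Let $p\in B_2$ be a point of an edge and let $r\le1$. Consider the subtree on one side of $p$, oriented away from $p$, and put $\psi=(1-d/r)_+$, where $d$ is the intrinsic distance from $p$. The support of $\psi$ has length at most $Cr$. Since $\sum\sigma k=0$ at each junction, $\sigma k(p)=-\int\sigma(\psi k)_s\,ds$. Thus $|k(p)|^2\le C(A_0/r+rA_1)$.

The jumps of $k_s$ at a junction are at most $C\|k\|_\infty^2$, because $\omega$ is continuous. Integrating along a path of length $r$, we get $|k_s(p)|^2\le C(A_1/r+rA_2+\|k\|_\infty^4)$. Optimizing in $r$,
$$\|k\|_\infty^2\le C\bigl(\sqrt{A_0A_1}+A_0\bigr),\qquad \|k_s\|_\infty^2\le C\bigl(\sqrt{A_1A_2}+A_1+\|k\|_\infty^4\bigr).\tag{3.3}$$

By (3.3) and Young's inequality, the right side of (3.1) is at most $-A_1+CA_0^3$. For $T_0$ small we obtain $A_0\le C$ and $\int_0^{T_1}A_1\,dt\le C$. In particular $\|k\|_\infty^4\le CA_1$ and $|Q|\le CA_1^{3/4}$. Hence, for a suitable constant $C_0$, the function
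$$Y=C_0+\int\varphi k_s^2\,d\mu_t-\tfrac23Q$$
is comparable with $A_1$.

By (3.3), the positive terms in (3.2) are at most $A_2+CA_1^{3/2}$. Therefore $Y'\le CA_1^{3/2}\le CA_1Y$. There is $t'\in(0,t)$ with $Y(t')\le C/t$, and Gronwall's lemma gives $Y(t)\le C/t$. ∎

## 4. Geometric Properties of the Networks

We first show that junctions cannot take part in higher multiplicity.

**Proposition 4.1.** *Let the tensions be non-resonant and let $\kappa\ge0$. Let $\mathbb S_j$ be regular networks in balls $B_{R_j}$, $R_j\to\infty$, with a bounded number of junctions and with length at most $\Lambda r$ in every ball of radius $r$. Suppose that*
$$\int_{\mathbb S_j\cap B_R}|\underline k+\kappa x^\perp|^2\,ds\to0\quad\text{for every }R.$$
*Then, along a subsequence, the junctions tend to infinity or to the points of a finite set $Z$ (vertices), and $\mathbb S_j$ converges to a closed set $\Sigma$ with the following properties.*

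1. *$\Sigma\setminus Z$ is a smooth embedded curve solving $\underline k+\kappa x^\perp=0$. Near each of its points, $\mathbb S_j$ consists of finitely many sheets converging in $C^1$. Their number (multiplicity) and their total weight are constant along each edge of $\Sigma$.*
2. *Near each vertex, $\mathbb S_j$ is a single tree, and $\Sigma$ consists of at least three arcs of multiplicity one. Their tangents satisfy $\sum\sigma\tau=0$, and the angles between consecutive ones lie in $(0,\pi)$.*

*Proof.* Pass to a subsequence along which each junction converges or diverges. Put $\eta=\delta/20$. By the Cauchy–Schwarz inequality, every point $z$ is the center of a ball $B=B_\rho(z)$ whose closure meets $Z$ at most in $z$, and in which $\int|k|\,ds\le\eta$ for large $j$.

By (2.2) there are no loops in $B$. So the components of $\mathbb S_j\cap B$ are arcs or trees reaching $\partial B$, and only boundedly many of them meet $B_{\rho/2}(z)$. The tangent varies by at most $\eta$ along each edge. Up to a subsequence, these edges converge in $C^1$ and weakly in $W^{2,2}$ to solutions of the equation, or shrink to $z$.

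If $z\notin Z$, the limit arcs cannot cross. If two of them meet, they are tangent, and hence coincide by uniqueness for the ordinary differential equation. This proves (1).

Let $z\in Z$. Call a component *central* if its distance from $z$ tends to zero. Up to a subsequence, the other components stay away from $z$. A central component divides $B$ into faces. Each face is bounded by a path in the component and by an arc of $\partial B$, of angle $\beta\ge0$. The path meets $\partial B$ at angles within $\eta+o(1)$ of $\pi/2$. If $\Theta$ is the sum of its exterior angles, the Gauss–Bonnet formula gives
$$|\Theta+\beta-\pi|\le4\eta .$$
In particular $\beta\le\pi+4\eta$.

If the component contains a junction, each of these paths has a corner, so $\Theta$ is the turning of a chain. Since $\Theta\le\pi+4\eta$, Lemma 2.1 gives $\delta\le\Theta\le\pi-\delta$, whence
$$\delta-4\eta\le\beta\le\pi-\delta+4\eta.\tag{4.1}$$
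A second central component would lie in one of these faces. It would then have a face of its own with $\beta\ge\pi+\delta-4\eta>\pi+4\eta$, which is impossible.

So there is only one central component. By (4.1), its outer edges converge to arcs whose consecutive tangents at $z$ form angles in $(0,\pi)$. Adding the Herring conditions over its junctions gives $\sum\sigma\tau=0$, since the inner edges shrink to $z$ and their total curvature tends to zero. ∎

We call an edge of $\Sigma$ *simple* if it has multiplicity one. Simple edges have weight less than $\sqrt2$ and the others have weight at least $2$, so the limit measure determines which edges are simple. By the proposition, *an edge that is not simple is a whole component of $\Sigma$, without vertices.*

The second property is a lower bound for the total curvature.

**Proposition 4.2.** *If the tensions admit no static tessellation, there is $c>0$, depending only on them, such that $\int_{\mathbb S}|k|\,ds\ge cN(\mathbb S)$ for every regular network on a flat torus.*

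*Proof.* Call a grain *flat* if it is a disc with $\Theta(G)=2\pi$. A flat grain has at most eight corners. If $G$ is not flat and has $m\ge1$ corners, then $|\Theta(G)-2\pi\chi(G)|\ge c'm$ for a constant $c'>0$. Indeed, this is clear if $\chi(G)\le0$ or if $m$ is large, and only finitely many values of $\Theta(G)$ remain.

By (2.1), it now suffices to find $m_0$ such that every junction is at most $m_0$ edges away from a corner of a grain that is not flat.

To each junction, with phases $i,j,l$, associate the triangle with vertices labelled $i,j,l$ and sides $\sigma_{ij},\sigma_{jl},\sigma_{il}$. Glue two triangles whenever their junctions are joined by an edge. The triangles around a flat grain close up with total angle $2\pi$.

Suppose that $m_0$ does not exist. There are finitely many labelled combinatorial balls of each radius, so a diagonal argument gives a surface made of these triangles, without boundary, with total angle $2\pi$ at every vertex. It is complete and flat. Its universal cover is therefore the plane, tiled edge to edge.

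The triangles are acute. Joining the circumcenters of adjacent ones divides the plane into bounded convex polygons, one around each vertex, and we give each polygon the phase of that vertex. The three edges at a circumcenter are orthogonal to the sides of its triangle and have the lengths of those sides as weights. So the Herring condition holds, and we have obtained a static tessellation, a contradiction. ∎

## 5. Blow Up and Self-Similar Solutions

In Sections 5–7 the tensions are non-resonant and $x_0\in\Omega$ is fixed. Given $\ell_j\to0$, set
$$\mathbb S^j_t=\ell_j^{-1}\bigl(\mathbb S_{T+\ell_j^2t}-x_0\bigr),\qquad t<0 .$$

By (M2), after passing to a subsequence, for almost every $t<0$ the networks $\mathbb S^j_t$ satisfy the hypotheses of Proposition 4.1 with $\kappa=1/(2|t|)$. We call such times *good*. With $W=\underline k+x^\perp$, formula (2.3) gives
$$\frac d{d\xi}\int\varphi\,e^{-|x|^2/2}d\tilde\mu=\int\bigl(\langle\nabla\varphi,W\rangle-\varphi|W|^2\bigr)e^{-|x|^2/2}d\tilde\mu .$$
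By (M1) and (M2), the left side has integral tending to zero over late intervals of bounded length. Hence, along a further subsequence, $\mathbb S^j_t$ converges as a measure, for *every* $t<0$, to $\sqrt{2|t|}\,\Sigma$. Here $\Sigma$ is a single weighted network as in Proposition 4.1, with $\kappa=1$. Every blow up limit arises in this way.

**Proposition 5.1.** *Either all the edges of $\Sigma$ are simple, or $\Sigma$ is a line through the origin. There are finitely many edges, and the unbounded ones lie on lines through the origin. If $\Sigma$ contains no loop, it is a cone.*

*Proof.* On each edge, $k=-\langle x,\nu\rangle$ implies that $ke^{-|x|^2/2}$ is constant. Since $|k|\le|x|$, this constant vanishes on unbounded edges, which therefore lie on lines through the origin. By the theorem of Abresch and Langer [AL], the only closed embedded solution is the unit circle. So a component without vertices is a line through the origin or the unit circle.

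Every component $\Sigma'$ is stationary for the weighted Gaussian length. Testing with constant vector fields and with the field $x$ gives
$$\int_{\Sigma'}\sigma\,x\,e^{-|x|^2/2}ds=0,\qquad\int_{\Sigma'}\sigma\,(1-|x|^2)\,e^{-|x|^2/2}ds=0.$$
Hence no component lies strictly on one side of a line through the origin or of the unit circle. A component without vertices is thus the whole of $\Sigma$. In particular, there are finitely many edges.

Suppose that $\Sigma$ is the circle and is not simple. At a good time, two consecutive sheets bound an annular grain without corners, whose area before rescaling is $O(\ell_j^2)$. By (2.1) the area of such a grain is constant in time. There are finitely many grains, so this is impossible.

Finally, $\sum\sigma k=-\langle x,\sum\sigma\nu\rangle=0$ at every vertex. The edges with $k\ne0$ therefore form a compact graph without vertices of order one, which is empty if there are no loops. In that case all the edges lie on lines through the origin. A vertex has three distinct tangent directions, so it can only be the origin. ∎

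**Lemma 5.2.** *Let $t\le0$. Suppose that near $(y,t)$ the limit flow is empty, or is a simple curve moving smoothly up to time $t$. Then $(y,t)$ has a neighborhood in which, for large $j$, the flows $\mathbb S^j$ have no junctions, and their curvatures and all their derivatives are uniformly bounded.*

*Proof.* The Gaussian density of the limit at $(y,t)$ is less than $\sqrt2<3/2$, so (M3) excludes junctions. At good times the unweighted length measures converge with multiplicity one, and (W) applies. ∎

## 6. Multiplicity One

It remains to exclude multiple lines. At good times there are no junctions near such a line, but a junction could still travel along it very fast during the remaining times. We rule this out first.

**Lemma 6.1.** *Suppose that $\Sigma$ is a line. For every $R$ and every compact interval $I\subset(-\infty,0)$, if $j$ is large, then $\mathbb S^j_t$ has no junctions in $B_R$ for all $t\in I$.*

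*Proof.* By Proposition 4.1, at each good time all junctions tend to infinity. Suppose that, along a subsequence, a junction $p_j(t)$ lies in $B_R$ at some time of $I$. Choose a good time $t'<\min I$ and a compact interval $I'\subset(-\infty,0)$ containing $t'$ and $I$ in its interior.

At good times $x^\perp\to0$ locally uniformly on $\mathbb S^j_t$. By (M1) and (M2),
$$\varepsilon_j=\int_{I'}\int_{\mathbb S^j_t\cap B_{R+3}}k^2\,ds\,dt\to0 .$$
Push this measure forward by $x\mapsto|x|$. The weak $L^1$ inequality for the maximal function gives $a_j\in(R,R+1)$ such that
$$\int_{I'}\int_{\mathbb S^j_t\cap\{a_j-r<|x|<a_j+r\}}k^2\,ds\,dt\le C\varepsilon_jr\qquad\text{for all }r\in(0,1).\tag{6.1}$$

The junction crosses the circle $|x|=a_j$ at some point $y_j$ and time $t_j\in(t',\max I]$. We may assume that $t_j$ converges. Let $r_j$ be the smallest $r>0$ such that
$$\max\{|p_j(t)-y_j|:\ t_j-r^2\le t\le t_j\}=r .$$
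For fixed $j$ and small $r$, the left side is $O(r^2)$. For fixed $r$, it tends to infinity with $j$, since the interval contains a fixed good time. Hence $r_j$ is well defined and $r_j\to0$.

Rescale parabolically about $(y_j,t_j)$ by the factor $1/r_j$. By (6.1), the new flows satisfy $\iint k^2\,ds\,dt\to0$ on compact subsets of $\mathbb R^2\times(-\infty,0]$. During $[-1,0]$, the junction stays in $\overline B_1$, reaches $\partial B_1$, and ends at the origin.

Apply Proposition 4.1 with $\kappa=0$ at a suitable time in $(-1,0)$. We obtain a straight network $\Sigma_0$ with at least one vertex and only finitely many. By (2.3), the new flows converge to the static network $\Sigma_0$ at all times.

We claim that all the edges of $\Sigma_0$ are simple. Otherwise one of its components is a full line. Starting from a vertex, we can always follow an edge that moves toward this line, because the angles at the vertices are less than $\pi$. There are finitely many vertices, so we reach the line, which is absurd.

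Thus $\Sigma_0$ has density less than $3/2$ away from its vertices. By (M3), every limit point of the positions of the junction during $[-1,0]$ is a vertex. But there are such limit points at every distance $d\in[0,1]$ from the origin, a contradiction. ∎

**Lemma 6.2.** *Suppose that $\Sigma$ is the $x_1$-axis and is not simple. Let $R,\varepsilon>0$ and let $I\subset(-\infty,0)$ be a compact interval. For large $j$ and all $t\in I$, the set $\mathbb S^j_t\cap(-R,R)^2$ consists of $m\ge2$ smoothly moving graphs $u^1<\dots<u^m$, with $|u^a|<\varepsilon$ and $|u^a_x|<\varepsilon$.*

*Proof.* We may assume $\varepsilon<\min\{1,R\}$. Enlarge $I$ so that its end points are good times, and work in the ball $B_{2R+4}$. For large $j$, the networks have no junctions there, and by (M3) they lie in the strip $|x_2|<\varepsilon$.

Let $L$ be a line, vertical or with slope at least $\varepsilon$ in absolute value, that meets $[-R,R]\times[-\varepsilon,\varepsilon]$. Its intersections with $\mathbb S^j_t$ stay in a compact part of the ball. By Angenent's theorem on zeros of parabolic equations [An], their number, counted with the weights, is finite and non-increasing in time, and it drops across every time of tangency.

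At both end points of $I$, the $C^1$ convergence shows that this number equals the weight of $\Sigma$, for large $j$ and simultaneously for all such $L$. Hence no tangency occurs in the interior of $I$, which gives the bound on the slope and the description by graphs. There are at least two graphs, because the weight is at least $2$. ∎

We conclude by showing that the gap between the sheets grows in the rescaled picture. The use of such a separation is a familiar idea for smooth flows, see for instance [BaK].

*Proof of Theorem A.* The set $\mathcal B$ of blow up limits at $x_0$ is compact and connected in a metric inducing weak convergence, being the limit set of a continuous precompact curve. Let $\mathcal M\subset\mathcal B$ be the closed subset of lines of weight at least $2$. By Proposition 5.1, we must show that $\mathcal M$ is empty. Suppose that it is not.

Graphs moving by curvature solve $u_t=(\arctan u_x)_x$. So the difference $w>0$ of two ordered graphs with slopes at most $1$ solves $w_t=(bw_x)_x$ with $1/2\le b\le1$. If $w$ is defined on $(-4,4)\times[-2,t_2]$, Moser's Harnack inequality [Mo] gives an absolute constant $H\geq 1$ such that
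$$\sup_{|x|\le1}w(x,t_1)\le H\inf_{|x|\le1}w(x,t_2)\qquad\text{if }-\tfrac32\le t_1\le t_2-\tfrac12,\ \ t_2<0.\tag{6.2}$$

Put $\theta=(8H)^{-2}$, and define $t^+$ by $T-t^+=\theta(T-t)$. Let $g(t)$ be the least distance between two distinct points of $(\mathbb S_t-x_0)/\sqrt{T-t}$ on the unit circle.

By Lemma 6.2 and an argument by contradiction, there are $\varepsilon>0$ and $t_0<T$ with the following property. If $t>t_0$ and $\operatorname{dist}(\tilde\mu_t,\mathcal M)<\varepsilon$, then the flow rescaled with $\ell=\sqrt{T-t}$ consists, after a rotation, of $m\ge2$ graphs in $(-4,4)^2\times[-2,-\theta]$, with heights and slopes less than $\theta/100$.

For such $t$, let $w^a=u^{a+1}-u^a$. Each graph crosses the circles of radii $1$ and $\sqrt\theta$ exactly twice, almost orthogonally. Therefore $0<g(t)\le2$, and
$$\tfrac12\min_a\inf_{|x|\le1}w^a(x,-1)\le g(t)\le2\min_a\sup_{|x|\le1}w^a(x,-1),$$
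$$g(t^+)\ge\frac1{2\sqrt\theta}\min_a\inf_{|x|\le1}w^a(x,-\theta).$$
By (6.2), it follows that
$$g(t^+)\ge2g(t),\qquad \min_a\sup_{|x|\le1}w^a(x,-\tfrac32)\le2Hg(t).\tag{6.3}$$

We claim that $\mathcal M$ is open in $\mathcal B$. Let $\mu=\lim\tilde\mu_{t_j}$ satisfy $\operatorname{dist}(\mu,\mathcal M)<\varepsilon$. By Section 5, the sequences $t_j^+,t_j^{++},\dots$ have the same blow up limit $\mu$. So, for each $d$, we can apply (6.3) $d$ times when $j$ is large, and obtain $g(t_j)\le2^{1-d}$. Thus $g(t_j)\to0$.

By the second inequality in (6.3), two of the graphs then have the same limit at time $-3/2$. So $\mu$ has an edge that is not simple, and $\mu\in\mathcal M$. This proves the claim.

By connectedness, $\mathcal M=\mathcal B$. Hence (6.3) holds for all $t$ close to $T$. Iterating it contradicts $0<g\le2$. ∎

## 7. Type II Singularities

**Lemma 7.1.** *For a sequence $\mathbb S^j$ as in Section 5, every point $(y,t)\ne(0,0)$ with $t\le0$ has a neighborhood in which the curvatures are uniformly bounded for large $j$.*

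*Proof.* By Theorem A, all the edges of $\Sigma$ are simple. Outside a compact set, $\Sigma$ consists of finitely many disjoint radial halflines. So Lemma 5.2 applies if $t=0$ and $y\neq0$. It also applies if $t<0$ and $y$ is not a vertex of $\sqrt{2|t|}\,\Sigma$.

Let $t<0$ and let $y$ be a vertex. By (2.1), the area of each disc grain bounded by a loop of the original flow is a positive affine function on $[0,T)$, and so is at least $c(T-t')$ at every time $t'$. Hence, at rescaled times near $t$, every loop of $\mathbb S^j$ in a bounded region encloses an area bounded below independently of $j$.

Choose $r$ so small that $B_{3r}(y)$ contains no such loop and $\overline B_{4r}(y)$ contains no other vertex. On a short time interval around $t$, Lemma 5.2 excludes junctions from $B_{3r}(y)\setminus B_r(y)$ and gives uniform bounds there. At each good time in this interval, $\limsup_j\int_{B_{3r}(y)}k^2\,ds$ is bounded by a constant independent of that time.

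After a dilation, the hypotheses of Proposition 3.1 therefore hold with a fixed $K$. We apply it starting from a good time just before $t$. ∎

*Proof of Theorem B.* Suppose that the bound $k^2\le C/(T-t)$ fails in every neighborhood of $x_0$. Then there are $t_j\to T$ and $x_j\in\mathbb S_{t_j}$ with $x_j\to x_0$ and $(T-t_j)k^2(x_j,t_j)\to\infty$. Rescale with
$$\ell_j=\max\{|x_j-x_0|,\sqrt{T-t_j}\}.$$
Along a subsequence, the rescaled points converge to some $(y,t)\ne(0,0)$, while the rescaled curvatures at these points diverge. This contradicts Lemma 7.1.

If a grain shrinks to $x_0$, there are loops in balls $B_r(x_0)$ with $r\to0$. Then (M1) and (2.2) show that the curvature is unbounded.

Conversely, suppose that no grain shrinks to $x_0$. We claim that some ball about $x_0$ contains no loop for $t$ near $T$. Otherwise one fixed disc grain lies in $B_{r_j}(x_0)$ at times $t_j\to T$, with $r_j\to0$. By the first part of the proof, its edges and junctions move with speed at most $C/\sqrt{T-t}$ near $x_0$. This is integrable, so the grain shrinks to $x_0$, a contradiction.

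By Proposition 4.1, a loop of $\Sigma$ is a limit of loops of $\mathbb S^j_t$. Hence $\Sigma$ has no loop, and it is a cone by Proposition 5.1. Lemma 5.2 excludes junctions from $(B_3\setminus B_1)\times[-1,0)$ and gives uniform bounds there. At good times, $\int_{B_3}k^2\,ds\to0$, because $x^\perp=0$ on a cone.

We may thus apply Proposition 3.1, with a fixed $K$, starting from a good time in $(-T_0,0)$. For one large $j$, it bounds the curvature of $\mathbb S^j$ near the origin up to time $0$. ∎

## 8. Coarsening

We now assume only that the tensions lie in $[1,\sqrt2)$, and we work on a square torus $\mathbb T$. We use a variant of the minimizing movements of [ATW, LS], which were extended to partitions in [Cb, BeK].

A *partition* is a map $u:\mathbb T\to\{1,\dots,q\}$ whose phases $E_i$ have finite perimeter. Its energy is
$$\mathcal E(u)=\sum_{i<j}\sigma_{ij}\,\mathcal H^1(\partial^*E_i\cap\partial^*E_j).$$
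This is lower semicontinuous in $L^1$, by the triangle inequality [AB]. We let $N(u)$ be the number of points at which at least three phases have positive upper density. For a regular network, it is the number of junctions.

For a nonconstant partition $v$, let $d_v(x)$ be the radius of the largest ball about $x$ on which $v$ is almost everywhere constant, and put
$$\mathcal W(u,v)=\int_{\mathbb T}\sigma_{u(x)v(x)}\,d_v(x)\,dx .$$
Let $u_0$ be any partition with $d_{u_0}>0$ almost everywhere, for instance a Voronoi tessellation. Given $h>0$, let $u_m$ minimize $\mathcal E(\cdot)+h^{-1}\mathcal W(\cdot,u_{m-1})$. Once the partition is constant, it is kept fixed. Set $u^h(t)=u_{\lceil t/h\rceil}$. The weights in $\mathcal W$ are chosen so that the formal limit is motion by curvature.

A *flat flow* is a family $u(t)$ such that, for some $h_j\to0$ and all $t\ge0$, we have $u^{h_j}(t)\to u(t)$ in $L^1$ and the limit
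$$e(t)=\lim_j\mathcal E(u^{h_j}(t))/|\mathbb T|$$
exists. Thus $e$ counts with multiplicity any interfaces that overlap in the limit. We put $n(t)=N(u(t))/|\mathbb T|$. Integrals involving $n$ are understood as upper integrals.

**Lemma 8.1.** *Every minimizer $u$ of $\mathcal E+h^{-1}\mathcal W(\cdot,v)$ is a regular network $\mathbb S$, with $|k|\le d_v/h$.*

*Proof.* Regularity of this kind is classical [W1, Le], and we include the argument. We have $\mathcal E(u)\le\mathcal E(u')+C_h|\{u\ne u'\}|$ for all $u'$. By the usual monotonicity and compactness arguments (see [Ma, Chapters 28 and 30]; the weights play no role), at every point of the support $\mathbb S$ of the interfaces, the blow ups subconverge with their energies to a minimizing cone. The density is upper semicontinuous.

A minimizing cone has two or three rays. Indeed, if it had more, two consecutive rays would form an angle of at most $\pi/2$. Their weighted directions would satisfy $|\sigma\tau+\sigma'\tau'|\ge\sqrt2>\max\sigma_{ij}$, and merging them along a short segment would lower the energy. So the cone is either a line, of density less than $\sqrt2$, or a Herring triod, of density at least $3/2$.

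Suppose that the cone at $x$ is a line between phases $a$ and $b$. By the coarea formula, there are arbitrarily small circles $\partial B_r(x)$ that meet both phases and on which the weighted number of jumps is less than $\sigma_{ab}+2$. Such a circle meets no third phase.

Let $U$ be the part of $B_r(x)$ occupied by the other phases. Assign $U$ to whichever of $a,b$ shares more boundary with it. This lowers the energy by at least $(1-2^{-1/2})\operatorname{Per}(U)\ge c|U|/r$, so $|U|=0$ for small $r$. By two-phase regularity, $\mathbb S$ is a $C^{1,\alpha}$ curve near $x$.

The Euler–Lagrange equation of this curve is
$$\sigma_{ab}\,k=\pm(\sigma_{a\,v(x)}-\sigma_{b\,v(x)})\,d_v(x)/h.$$
The right side is a Lipschitz function of $x$. Hence the curve is $C^2$, and $|k|\le d_v/h$ by the triangle inequality.

The remaining points are isolated. Otherwise a blow up would give a minimizing cone with density at least $3/2$ at a point other than the origin. Near each such point, $\mathbb S$ consists of finitely many arcs with bounded curvature issuing from it. Since the tangent cone is a triod whose rays have weight less than $2$, there are exactly three arcs, and they satisfy the Herring condition. ∎

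**Lemma 8.2.** *Such a minimizer satisfies $h\int_{\mathbb S}k^2\,ds\le C(\mathcal E(v)-\mathcal E(u))$, with $C$ universal.*

*Proof.* We argue as in [LS]. Write $d=d_v$ and let $r\le d(x)/3$. Replacing $u$ by $v$ in $B_r(x)$ does not increase $\mathcal W$. Hence, for almost every such $r$,
$$\mathcal H^1(\mathbb S\cap B_r(x))\le\sqrt2\,\mathcal H^1(\{u\ne v\}\cap\partial B_r(x)).$$
This gives $\mathcal H^1(\mathbb S\cap B_r(x))\le Cr$. Together with the isoperimetric inequality, it also gives $|\{u\ne v\}\cap B_r(x)|\ge cr^2$ when $x\in\mathbb S$.

If $|x-y|<d(x)/4$, then $|x-y|<d(y)/3$. By Fubini's theorem,
$$\begin{aligned}\int_{\mathbb S}d^2\,ds&\le C\int_{\mathbb S}\bigl|\{u\ne v\}\cap B_{d(x)/4}(x)\bigr|\,ds(x)\\&\le C\int_{\{u\ne v\}}\mathcal H^1\bigl(\mathbb S\cap B_{d(y)/3}(y)\bigr)\,dy\le C\,\mathcal W(u,v).\end{aligned}$$
To conclude, use $|k|\le d/h$ and $\mathcal W(u,v)\le h(\mathcal E(v)-\mathcal E(u))$. ∎

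**Proposition 8.3.** *Every sequence $h\to0$ has a subsequence defining a flat flow that starts from $u_0$.*

*Proof.* For $\rho>0$ we have
$$|\{u_m\ne u_{m-1}\}|\le|\{d_{u_{m-1}}\le\rho\}|+\mathcal W(u_m,u_{m-1})/\rho .$$
For $m=1$ and $\rho=\sqrt h$, the right side tends to zero with $h$.

Let $v$ be a regular network and let $\rho$ be small. A component of length less than $\rho$ satisfies $\int|k|\,ds\ge c$, by the first identity in (2.3) applied to the position vector. Hence it has $\int k^2\,ds\ge c/\rho$. Estimating the $\rho$-neighborhoods of the long and the short components separately, we get
$$|\{d_v\le\rho\}|\le C\rho\,\mathcal E(v)+C\rho^3\int k^2\,ds .$$

Sum over $M$ consecutive steps with $m\geq2$, taking $\rho=\sqrt{h/M}$ and using Lemma 8.2. The total area that changes phase is at most $C\mathcal E(u_0)\sqrt{Mh}$. The statement now follows from compactness in $BV$, the Ascoli–Arzelà theorem, and Helly's theorem for the monotone energies. ∎

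*Proof of Theorem C.* By Proposition 4.2 and the Cauchy–Schwarz inequality, every regular network satisfies
$$cN^2\le\mathcal E\int k^2\,ds.\tag{8.1}$$
Along a smooth flow, $\mathcal E'=-\int\sigma k^2\,ds$, so $(\mathcal E^2)'\le-2cN^2$. Dividing by $|\mathbb T|^2$ proves (1.1) for piecewise smooth flows.

For the discrete scheme, Lemma 8.2 gives
$$h\,\mathcal E(u_m)\int k^2\,ds\le C\bigl(\mathcal E(u_{m-1})^2-\mathcal E(u_m)^2\bigr).$$
By Fatou's lemma, (1.1) for flat flows will follow if we show that, for each $t>0$,
$$cN(u(t))^2\le\liminf_j\ \mathcal E(u^{h_j}(t))\int k^2\,ds.\tag{8.2}$$

We may assume that the right side is finite and is attained as a limit. We may also assume that $e(t)>0$, since otherwise $u(t)$ is constant. Then the lengths and $\int k^2\,ds$ are bounded, and by (8.1) so is the number of junctions. Along a subsequence, the junctions converge to a finite set $Z$, and $c(\#Z)^2$ is at most the right side of (8.2).

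Near a point $x\notin Z$, the networks consist of boundedly many disjoint, almost straight arcs, which subconverge in $C^1$. The limit arcs through $x$ are mutually tangent, and $u(t)$ is locally constant off the limit arcs. So at most two phases have positive upper density at $x$. Hence $N(u(t))\le\#Z$, which proves (8.2).

It remains to deduce (1.2). We have $D^{-2}\le\min\{e^2,n^2/e^2\}$. The times $t\le T$ at which $e^2<1/T$ contribute at most $1$ to the integral. The other times are covered by at most $1+\log_2^+(e(0)^2T)$ intervals, on each of which $y/2<e^2\le y$ for some $y>0$. On such an interval, (1.1) gives $\int n^2/e^2\,dt\le1/c$. ∎

## 9. Open Problems

The main case left open is that of equal tensions. Three consecutive corners then turn by exactly $\pi$, so the proof of Proposition 4.1 breaks down, and the honeycomb is a static tessellation. We list some further questions.

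1. Theorems A and B describe a smooth flow up to a singular time, while Theorem C continues through singularities in a weak sense. For non-resonant tensions, is every flat flow starting from a regular network smooth except at finitely many times?

2. Theorem C concerns the larger of two lengths. No bound on $1/e$ alone is possible, as parallel lines show. We expect that the density of junctions satisfies $n(t)\le C/t$ up to logarithms. When $n$ is non-increasing, (1.1) gives only $n(t)\le Ce(0)/\sqrt t$.

3. For larger ratios of the tensions, quadruple junctions can be stable, and the simulations in [HSC] show that they can stop the growth. Which tensions force coarsening in that range?

## References

[AB] L. Ambrosio, A. Braides, *Functionals defined on partitions in sets of finite perimeter II*, J. Math. Pures Appl. 69 (1990).

[AL] U. Abresch, J. Langer, *The normalized curve shortening flow and homothetic solutions*, J. Diff. Geom. 23 (1986).

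[An] S. Angenent, *The zero set of a solution of a parabolic equation*, J. Reine Angew. Math. 390 (1988).

[ATW] F. Almgren, J. Taylor, L. Wang, *Curvature-driven flows: a variational approach*, SIAM J. Control Optim. 31 (1993).

[BaK] R. Bamler, B. Kleiner, *On the multiplicity one conjecture for mean curvature flows of surfaces*, arXiv:2312.02106.

[BeK] G. Bellettini, S. Kholmatov, *Minimizing movements for mean curvature flow of partitions*, SIAM J. Math. Anal. 50 (2018).

[BR] L. Bronsard, F. Reitich, *On three-phase boundary motion and the singular limit of a vector-valued Ginzburg–Landau equation*, Arch. Rational Mech. Anal. 124 (1993).

[BT] J. Burke, D. Turnbull, *Recrystallization and grain growth*, Progr. Metal Phys. 3 (1952).

[Ca] J. Cahn, *Stability, microstructural evolution, grain growth, and coarsening in a two-dimensional two-phase microstructure*, Acta Metall. Mater. 39 (1991).

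[Cb] D. Caraballo, *A variational scheme for the evolution of polycrystals by curvature*, Ph.D. thesis, Princeton, 1996.

[Ec] K. Ecker, *Regularity Theory for Mean Curvature Flow*, Birkhäuser, 2004.

[HSC] E. Holm, D. Srolovitz, J. Cahn, *Microstructural evolution in two-dimensional two-phase polycrystals*, Acta Metall. Mater. 41 (1993).

[Hu] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Diff. Geom. 31 (1990).

[INS] T. Ilmanen, A. Neves, F. Schulze, *On short time existence for the planar network flow*, J. Diff. Geom. 111 (2019).

[KO] R. Kohn, F. Otto, *Upper bounds on coarsening rates*, Comm. Math. Phys. 229 (2002).

[Le] G. P. Leonardi, *Infiltrations in immiscible fluids systems*, Proc. Roy. Soc. Edinburgh A 131 (2001).

[LS] S. Luckhaus, T. Sturzenhecker, *Implicit time discretization for the mean curvature flow equation*, Calc. Var. 3 (1995).

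[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

[MMN] A. Magni, C. Mantegazza, M. Novaga, *Motion by curvature of planar networks II*, arXiv:1301.3352.

[MNP1] C. Mantegazza, M. Novaga, A. Pluda, *Motion by curvature of networks with two triple junctions*, arXiv:1606.08011.

[MNP2] C. Mantegazza, M. Novaga, A. Pluda, *Type-0 singularities in the network flow – Evolution of trees*, arXiv:2207.03879.

[MNPS] C. Mantegazza, M. Novaga, A. Pluda, F. Schulze, *Evolution of networks with multiple junctions*, arXiv:1611.08254.

[MNT] C. Mantegazza, M. Novaga, V. M. Tortorelli, *Motion by curvature of planar networks*, arXiv:math/0302164.

[Mo] J. Moser, *A Harnack inequality for parabolic differential equations*, Comm. Pure Appl. Math. 17 (1964).

[Mu] W. Mullins, *Two-dimensional motion of idealized grain boundaries*, J. Appl. Phys. 27 (1956).

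[W1] B. White, *Existence of least-energy configurations of immiscible fluids*, J. Geom. Anal. 6 (1996).

[W2] B. White, *A local regularity theorem for mean curvature flow*, Ann. of Math. 161 (2005).
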